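# Beilinson's regulator on $K_{2n}$ of a curve, in every weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, for every $n\ge2$ and with no conjectural hypothesis, that the regulator of every element of $K_{2n}$ of a curve over a number field is an integral of products of logarithms of algebraic functions, attached to a polylogarithmic cocycle. For $K_8$ we obtain the formula conjectured by Goncharov, previously known for $K_4$ and $K_6$. We deduce formulae for $L(E,5)$ and $L(E,6)$ for every elliptic curve $E/\mathbb Q$. A main step is the cofreeness assertion of Goncharov's freeness conjecture, for formal multiple polylogarithms over an algebraically closed field.

## 1. Introduction

Let $C$ be a smooth projective connected curve over a number field, with function field $F$. Write $C(\mathbb C)$ for its complex points as a $\mathbb Q$-scheme. Beilinson's regulator
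$$\operatorname{reg}:K_{2n}^{(n+1)}(C)\to H^1(C(\mathbb C),\mathbb R(n)),\qquad n\ge2,$$
is determined by its integrals against $\bar\eta$, for holomorphic 1-forms $\eta$. Goncharov [G1] conjectured that for every $\alpha$
$$\int\operatorname{reg}(\alpha)\wedge\bar\eta=\sum_jq_j\int\log|g_j|\log^{n-2}|f_j|\,\bigl(\log|f_j|\,d\log(1-f_j)-\log|1-f_j|\,d\log f_j\bigr)\wedge\bar\eta. \tag{1}$$
Here $q_j\in\mathbb Q$, $f_j,g_j\in F^\times$, and $\sum q_j\{f_j\}_n\otimes g_j$ is a polylogarithmic cocycle without residues.

### Previous results

- De Jeu [dJ, Theorems 5.4 and 5.6], using work of Goncharov, showed that for $n=2,3$ the image of the regulator is exactly the set of these integrals. For $n\ge4$ he obtained the formula only on a subgroup, assuming the Beilinson–Soulé conjecture.
- Goncharov and Rudenko [GR] constructed the maps from $K$-theory to the weight four complex and compared them with the regulator. This is the case $n=3$. For $n=2$, Bolbachan [Bo] identified the relevant cohomology group with $K_4^{(3)}(F)$; see also [KRS1].
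- Kupers, Rudenko and Sierra [KRS2] constructed maps from rank-graded $K$-groups to the cohomology of a Lie coalgebra of multiple polylogarithms, in all weights. For number fields, in cohomological degree one, they compared these maps with Borel's regulator. Curves require degree two.
- Charlton, Gangl, Radchenko and Rudenko [CGRR] showed that Theorem B below would follow from Goncharov's depth conjecture, which is open.

To my knowledge, no formula of this kind for all of $K_{2n}^{(n+1)}(C)$ was known for any $n\ge4$.

### New results

Let $L(F)=\bigoplus_{w\ge1}L_w(F)$ be the Lie coalgebra of formal multiple polylogarithms of [CMRR], recalled in §2. It has cobracket $\delta$, and $L_1=F^\times\otimes\mathbb Q$. Put $P_1=L_1$ and
$$P_w=\{b\in L_w:\ \delta b\in L_{w-1}\wedge L_1\}\qquad(w\ge2).$$
The co-Jacobi identity gives $\delta P_w\subset P_{w-1}\wedge L_1$. The space $P_w$ contains the span $B_w$ of the classical polylogarithms $\{f\}_w$. These satisfy $\delta\{f\}_w=\{f\}_{w-1}\wedge f$, where $\{f\}_1=1-f$.

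Define 1-forms $\vartheta$, linearly and recursively, by
$$\vartheta(b)=\sum\bigl(\log|g|\,d\log h-\log|h|\,d\log g\bigr)\quad\text{if } b\in P_2,\ \delta b=\sum h\wedge g,$$
$$\vartheta(b\wedge g)=\log|g|\,\vartheta(b)\quad(b\in P_w,\ w\ge2),\qquad \vartheta(b)=\vartheta(\delta b)\quad(b\in P_w,\ w\ge3).$$
For $\xi\in P_n\wedge L_1$, the form $\vartheta(\xi)$ is a rational combination of forms $\log|h_1|\cdots\log|h_n|\,d\log h_0$. For $\xi=\{f\}_n\wedge g$ it is the form in (1).

**Theorem A.** *Let $n\ge2$ and $\alpha\in K_{2n}^{(n+1)}(C)$. There are a finite cover $\pi:C'\to C$, with function field $F'$, and an element $\xi=\sum b_j\wedge g_j$, with $b_j\in P_n(F')$ and $g_j\in F'^\times$, such that:*

1. *$\sum\delta b_j\wedge g_j=0$ in $\Lambda^3L(F')$;*
2. *$\sum\operatorname{ord}_x(g_j)\,b_j(x)=0$ in $L_n(\kappa(x))$ for every closed point $x\in C'$, where $b_j(x)$ is the specialization of $b_j$;*
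3. *for every holomorphic 1-form $\eta$ on $C(\mathbb C)$,*
$$\int_{C(\mathbb C)}\operatorname{reg}(\alpha)\wedge\bar\eta=\int_{C'(\mathbb C)}\vartheta(\xi)\wedge\pi^*\bar\eta .$$

*If $n\le5$, one can take $C'=C$. If $n\le4$, one can also take $b_j=q_j\{f_j\}_n$. In particular, (1) holds on all of $K_8^{(5)}(C)$.*

**Theorem B.** *If $F$ is algebraically closed of characteristic zero, then $\bar L(F)=L(F)/L_1(F)$ is a cofree graded Lie coalgebra; equivalently, $H^2(\bar L(F))=0$. For every field of characteristic zero, $H^2(\bar L(F))$ vanishes in weights $\le6$.*

Let $E/\mathbb Q$ be an elliptic curve. Write $E(\mathbb C)=\mathbb C/\Lambda$, using a differential defined over $\mathbb Q$. Let $A$ be the covolume of $\Lambda$, and let $\Omega^+$ and $i\Omega^-$ be nonzero real and imaginary periods. Put $\chi_\gamma(z)=\exp(\pi(z\bar\gamma-\bar z\gamma)/A)$. The generalized Eisenstein–Kronecker series is
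$$\mathcal K_n(z_0,\dots,z_n)=\sum_{\substack{\gamma_i\in\Lambda\setminus0\\ \gamma_0+\dots+\gamma_n=0}}\bar\gamma_0\prod_{i=0}^n\frac{\chi_{\gamma_i}(z_i)}{|\gamma_i|^2}.$$

**Corollary C.** *The number $L(E,5)/(A^4\Omega^+)$ is a rational linear combination of values of $\mathcal K_4$ at points of $E(\bar{\mathbb Q})$. The same holds for $L(E,6)/(A^5\Omega^-)$ with $\mathcal K_5$.*

The analogues for $L(E,3)$ and $L(E,4)$ come from [G1] and [GR].

**What is not proved.** For $n\ge4$ I do not prove the converse inclusion, that every such cocycle gives the regulator of an element of $K$-theory. Relations between classical polylogarithms are read in $L$; the space $B_w$ is a quotient of Goncharov's higher Bloch group, conjecturally equal to it. The equality $P_w=B_w$ for $w\ge5$ is part of the depth conjecture, and is neither proved nor used.

**Plan.** We construct Chern classes with values in the cohomology of $L(F)$ from a projective bundle formula (§4). Theorem B (§3) moves the resulting cocycle into $P_n\wedge L_1$. A gauge transformation then computes its regulator (§5).

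## 2. Formal multiple polylogarithms

All fields, including residue fields, have characteristic zero. Vector spaces are over $\mathbb Q$. For a Lie coalgebra $M$, we regard $\Lambda M$ as a differential graded algebra, with cohomology $H^*(M)$.

We recall the definition in [CMRR, §2]. The space $\mathcal A_w(F)$ is spanned by symbols $\operatorname{Cor}(x_0,\dots,x_w)$ with $x_i\in F$. They are invariant under cyclic permutation and translation, and under scaling if $w\ge2$. One imposes $\operatorname{Cor}(0,\dots,0)=\operatorname{Cor}(1,0,\dots,0)=0$. In weight one, $\operatorname{Cor}(x,y)=y-x\in F^\times\otimes\mathbb Q$ for $x\neq y$. With indices modulo $w+1$,
$$\delta\operatorname{Cor}(x_0,\dots,x_w)=\sum_{j=0}^w\sum_{i=1}^{w-1}\operatorname{Cor}(x_j,\dots,x_{j+i})\wedge\operatorname{Cor}(x_j,x_{j+i+1},\dots,x_{j+w}). \tag{2}$$
We call the terms with a given $j$ the *cuts at* $x_j$.

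Let $\nu$ be a discrete valuation with uniformizer $\varpi$ and residue field $\kappa$. The specialization $\operatorname{Sp}_\nu:\mathcal A(F)\to\mathcal A(\kappa)$ translates one entry to $0$, scales by a power of $\varpi$ to make the tuple primitive, and reduces. It commutes with $\delta$. It is independent of $\varpi$ in weights $\ge2$.

Put $L_1=\mathcal A_1$. For $w\ge2$, $L_w(F)$ is the quotient of $\mathcal A_w(F)$ by all $\operatorname{Sp}_{t\to0}R-\operatorname{Sp}_{t\to1}R$, where $R\in\mathcal A_w(F(t))$ and $\delta R=0$ in $\Lambda^2L(F(t))$. The points $0,1$ may be replaced by any two points of $\mathbb P^1(F)$. The functor $L$ commutes with filtered unions of fields.

Let $D_d\subset L$ be the span of the correlators with at most $d+1$ nonzero entries. This is the depth filtration. Write $0^k$ for a string of $k$ zeros. With $x_0=1$ and $x_i=a_1\cdots a_i$, the multiple polylogarithms of [CMRR] satisfy
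$$\operatorname{Li}_{n_1,\dots,n_d}(a_1,\dots,a_d)\equiv(-1)^d\operatorname{Cor}(x_0,0^{n_1-1},x_1,\dots,0^{n_d-1},x_d)\pmod{D_{d-1}}.$$
We normalize $\{a\}_w=\operatorname{Cor}(1,0^{w-1},a)$. We use the following known results.

**(F1)** [CMRR] The map $L(F)\to L(F(t))$ is injective. In weights $\ge2$ it is bijective on $\ker\delta$.

**(F2)** [CMRR] For fixed $x$, the function $u\mapsto\operatorname{Cor}(u,x)$ on words vanishes on shuffle products of nonempty words.

**(F3)** [CMRR] The quasi-shuffle and distribution relations hold. In particular, modulo $D_{d-1}$, $\operatorname{Li}$ vanishes on shuffle products of nonempty words in the pairs $(n_i,a_i)$, and
$$\operatorname{Li}_{n_1,\dots,n_d}(a_1^2,\dots,a_d^2)\equiv2^{\sum n_i-d}\sum\operatorname{Li}_{n_1,\dots,n_d}(\pm a_1,\dots,\pm a_d).$$

**(F4)** [CRR, Theorem 1] Let $w=\sum n_i$. Modulo $D_{d-1}$, $\operatorname{Li}_{n_1,\dots,n_d}(a_1,\dots,a_d)$ is a rational combination of values of $\operatorname{Li}_{w-d+1,1,\dots,1}$ at monomials in roots of the $a_i$ and roots of unity.

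**(F5)** $P_w(F)=B_w(F)$ for $2\le w\le4$. For $w=2,3$ this says $L_w=B_w$. For $w=4$ it is the weight four case of the depth conjecture, which rests on Gangl's theorem [Ga]; see [GR] and [MR].

**(F6)** [G2, CMRR] Let $X$ be a smooth complex variety. A correlator of functions whose differences are units or zero defines a framed variation of Hodge–Tate structures on $X$, modulo products, and (2) holds for these. For a subfield $F\subset\mathbb C$, the resulting Hodge realization factors through $L(F)$.

We use (F3) and (F4) only when the weight exceeds $d$. In that range specialization at nonzero values of the variables is substitution. So these identities in independent variables hold for all nonzero arguments.

The next lemma answers, for our fields, a question in [CMRR, §2.3].

**Lemma 2.1.** *For every discrete valuation $\nu$, the map $\operatorname{Sp}_\nu$ descends to $L(F)\to L(\kappa)$.*

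*Proof.* Induct on the weight $w$, for all valued fields at once. Weight one is clear. Let $R\in\mathcal A_w(F(t))$ have zero cobracket in $\Lambda^2L(F(t))$.

For $\rho=p/q\ge0$ in lowest terms, put $\nu_\rho(\sum a_jt^j)=\min(\nu(a_j)+j\rho)$. This is a discrete valuation with residue field $\kappa(s)$, where $s$ is the class of $t^q/\varpi^p$. By induction $R_\rho=\operatorname{Sp}_{\nu_\rho}R$ has zero cobracket in $\Lambda^2L(\kappa(s))$. So its specializations at $s=0,1,\infty$ agree in $L(\kappa)$.

Write each term of $R$ as $\operatorname{Cor}(0,\sum a_jt^j)$, with vectors $a_j\in F^w$. Its contribution to $\operatorname{Sp}_{s\to0}R_\rho$ is $\operatorname{Sp}_\nu\operatorname{Cor}(0,a_j)$, where $j$ is the smallest index minimizing $\nu(a_j)+j\rho$. For $s\to\infty$ one takes the largest such index.

Let $\rho$ increase from $0$ through the finitely many values at which some minimizer changes. The smallest minimizer at one value is the largest at the next. At the end it is the least $j$ with $a_j\ne0$. Hence
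$$\operatorname{Sp}_{s\to0}R_0=\operatorname{Sp}_\nu\operatorname{Sp}_{t\to0}R\quad\text{in }L(\kappa).$$
Replacing $t$ by $t-1$ leaves $\nu_0$ unchanged and gives $\operatorname{Sp}_{s\to1}R_0=\operatorname{Sp}_\nu\operatorname{Sp}_{t\to1}R$. The two left sides agree. ∎

Extend $\nu:L_1\to\mathbb Q$ by zero to $L$. Define the residue $\partial:\Lambda^2L(F)\to L(\kappa)$ by
$$\partial(b\wedge g)=\nu(g)\operatorname{Sp}b-\nu(b)\operatorname{Sp}g.$$
Let $a$ have weight $\ge2$. Replacing $\varpi$ by $\varpi/u$ changes $(\Lambda^2\operatorname{Sp})\delta a$ by $\partial\delta a\wedge u$, and does not change $\delta\operatorname{Sp}a$. Taking $u=2$ and $u=3$ gives
$$\partial\delta=0. \tag{3}$$
Equivalently, if $\varepsilon$ is a new generator of weight one with $\delta\varepsilon=0$, then
$$\operatorname{Sp}+\,\nu\varepsilon:L(F)\to L(\kappa)\oplus\mathbb Q\varepsilon \tag{4}$$
is a map of Lie coalgebras.

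## 3. Proof of Theorem B

In this section we work in $\bar L$. There $D_0=0$. Translation invariance gives $\bar L_w\subset D_{w-1}$.

The cobracket respects the depth filtration. Indeed, for a correlator with $d+1$ nonzero entries, a cut at a nonzero entry has total depth $\le d$, and a cut at a zero entry has total depth $\le d-1$.

For $k\ge1$ and $a_i\in F^\times$ put
$$Z_k(a_1,\dots,a_d)=\operatorname{Cor}(0^k,x_0,\dots,x_d),\qquad x_i/x_{i-1}=a_i .$$
Modulo total depth $\le d-1$,
$$\delta Z_k(a_1,\dots,a_d)\equiv-\sum_{0<j<d}\ \sum_{\substack{p+q=k\\p,q\ge1}}Z_p(a_1,\dots,a_j)\wedge Z_q(a_{j+1},\dots,a_d). \tag{5}$$
To see this, consider a cut at $x_j$. A factor without a zero entry loses one unit of depth by translation. So the cut must divide the block of zeros, and these cuts give (5). For $d=2$ formula (5) is an equality, since $D_0=0$. This family of functions, and the use of distribution relations to separate weights, also appear in [CGRR].

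By (F2), for every word $u$,
$$\operatorname{Cor}(0^k,x,u,y)=(-1)^k\sum_v\operatorname{Cor}(x,v,y), \tag{6}$$
where $v$ runs over the shuffles of $0^k$ with $u$. Hence the $\operatorname{Li}_{n_1,\dots,n_d}$ span $D_d/D_{d-1}$, and
$$Z_k(a_1,\dots,a_d)\equiv(-1)^{k+d}\sum_{n_1+\dots+n_d=k+d}\operatorname{Li}_{n_1,\dots,n_d}(a_1,\dots,a_d)\pmod{D_{d-1}}. \tag{7}$$

### Algebraically closed fields

Let $G=\operatorname{gr}^D\bar L=\bigoplus_{k,d\ge1}G_{k,d}$, where $G_{k,d}$ has depth $d$ and weight $k+d$. The filtration is finite in each weight, so it suffices to prove $H^2(G)=0$.

Let $W_d$ be the vector space with basis the words of length $d$ in the set $F^\times$. The linear maps $Z_k:W_d\to G_{k,d}$ have three properties.

- They are surjective. This is (F4), because the zeros in the correlator for $\operatorname{Li}_{k+1,1,\dots,1}$ are consecutive.
- They vanish on shuffle products, by (7) and (F3).
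- They satisfy $Z_kT=2^{-k}Z_k$, where $T$ replaces each letter by the formal sum of its two square roots. This also follows from (7) and (F3).

Fix $K\ge1$. The sum of the $G_{k,d}$ with $k>Kd$ is a coideal. Let $G^K=\bigoplus_{k\le Kd}G_{k,d}$ be the quotient. Words modulo shuffle products, with the deconcatenation cobracket, form the cofree Lie coalgebra on the set $F^\times$. By (5),
$$u\longmapsto-\sum_{k=1}^{Kd}Z_k(u)\qquad(u\in W_d)$$
is a homomorphism from this cofree coalgebra to $G^K$. It preserves the grading by $d$.

This homomorphism is surjective. Indeed, the numbers $2^{-k}$ are distinct, so a suitable polynomial in $T$ isolates any one $Z_k$.

Now restrict to a finite alphabet. The image is a subcoalgebra of $G^K$, finite-dimensional in each depth. Its graded dual is a Lie subalgebra of a free Lie algebra, so it is free by the Shirshov–Witt theorem. The image therefore has $H^2=0$. Since $G^K$ is the filtered union of these images, $H^2(G^K)=0$.

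The complexes $\Lambda G$ and $\Lambda G^K$ agree in bidegrees $(k,d)$ with $k\le K$. As $K$ is arbitrary, $H^2(G)=0$.

### Arbitrary fields, in weights at most six

Put $e_k(a)=Z_k(a)=(-1)^k\{a\}_{k+1}$. From (6) and (F3),
$$\operatorname{Cor}(x,0^p,y,0^q)=(-1)^p\tbinom{p+q}{p}e_{p+q}(y/x),$$
$$e_k(1/a)=(-1)^ke_k(a),\qquad e_k(a^2)=2^k\bigl(e_k(a)+e_k(-a)\bigr).$$

In weights $\le3$ we have $\Lambda^2\bar L=0$. In weight four, the elements $\delta Z_2(a,b)=-e_1(a)\wedge e_1(b)$ span $\Lambda^2L_2$. In weight five,
$$\delta Z_3(a,b)=-e_1(a)\wedge e_2(b)-e_2(a)\wedge e_1(b).$$
Replacing $a$ by $1/a$ separates the two terms, so every element of $L_2\wedge L_3$ is a coboundary.

A cocycle of weight six lies in $(L_4\otimes L_2)\oplus\Lambda^2L_3$. Applying $\delta\otimes1$ to its first component gives an element of the kernel of $\Lambda^2L_2\otimes L_2\to\Lambda^3L_2$. This kernel is spanned by the elements $(u\wedge v)\otimes w-(v\wedge w)\otimes u$. By (5), $\delta Z_3(a,b,c)$ yields this element for $u,v,w=e_1(a),e_1(b),e_1(c)$. By (F5), we may therefore assume that the cocycle lies in $B_2\wedge B_4+\Lambda^2B_3$. We show that this whole space consists of coboundaries.

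Let $\beta(a,b)$ be the class of $e_1(a)\wedge e_3(b)$ modulo coboundaries. Comparing $\delta Z_4(a,b)$ with $\delta Z_4(1/a,b)$ shows that $e_2(a)\wedge e_2(b)$ is a coboundary and that $\beta$ is symmetric. Duplication in the two variables then gives
$$2\bigl(\beta(a,b)+\beta(-a,b)\bigr)=\beta(a^2,b)=8\bigl(\beta(a,b)+\beta(-a,b)\bigr).$$
So $\beta(-a,b)=-\beta(a,b)$.

Put $a=y/x$, $b=z/y$, $c=x/z$. The cuts of $\operatorname{Cor}(x,0,y,z,0,0,0)$ at $x$, $y$ and $z$ contribute respectively
$$\beta(a,c),\qquad \beta(a,b)-3\beta(b,a),\qquad \beta(b,c).$$
Thus $\beta(a,c)+\beta(b,c)=2\beta(a,b)$ whenever $abc=1$. Permuting $a,b,c$ gives $\beta(a,b)=\beta(a,c)$. Applying this to $(-a,b,-c)$ gives $-\beta(a,b)=\beta(a,c)$. Hence $\beta=0$. ∎

## 4. Chern classes

In this section fields are countable, and so embed in $\mathbb C$.

### Good open sets

Define *good* open subsets of $\mathbb P^r_F$ inductively. The point $\mathbb P^0$ is good. For $r\ge1$, a good set is
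$$U=\operatorname{pr}^{-1}(U_0)\setminus(H_1\cup\dots\cup H_s).$$
Here $\operatorname{pr}$ is the projection from an $F$-point $p$, the set $U_0\subset\mathbb P^{r-1}$ is good, and the $H_i$ are hyperplanes that miss $p$ and are disjoint over $U_0$. Thus $U$ is $U_0\times\mathbb A^1$ minus $s$ disjoint graphs $t=a_i$. It is the complement of a fibre-type arrangement, a linear version of Artin's good neighbourhoods.

Let $R$ be a discrete valuation ring with fraction field $F$ and residue field $\kappa$, or let $R=F=\kappa$. For a hyperplane complement $U=\mathbb P^r_F\setminus\bigcup H_i$, put $\bar U=\mathbb P^r_\kappa\setminus\bigcup\bar H_i$. Bars denote reduction.

**Lemma 4.1.** *For every point $y\in\bar U$ there is a good $V\subset U$ with $y\in\bar V$.*

*Proof.* We may replace $y$ by a $\kappa$-point of $\bar U$ in the smallest $\kappa$-linear subspace containing $y$. Choose $p$ so that $\bar p$ differs from $y$, lies on no $\bar H_i$, and lies on none of the hyperplanes spanned by $y$ and $\overline{H_i\cap H_j}$, $i\ne j$. This is possible because $\kappa$ is infinite.

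The sets $\operatorname{pr}(H_i\cap H_j)$ are hyperplanes (empty if $r=1$), and their reductions miss $\operatorname{pr}(y)$. By induction there is a good $U_0$ avoiding them, with $\operatorname{pr}(y)\in\bar U_0$. Take $V=\operatorname{pr}^{-1}(U_0)\setminus\bigcup H_i$. ∎

For good $U$, let $L(U)\subset L(F(U))$ be the span of the correlators of regular functions whose differences are units or zero. It is a subcoalgebra containing $L(F)$. Put $Q(U)=L(U)/L(F)$.

Let $OS(U)\subset\Omega^*_{U/F}$ be the Orlik–Solomon algebra, generated over $\mathbb Q$ by the forms $d\log f$ for units $f$. By Brieskorn's theorem, $OS(U)\otimes\mathbb C$ is the cohomology of the complex manifold defined by $U$ and an embedding $F\subset\mathbb C$.

Let $\mathfrak h(U)$ be the holonomy Lie algebra, the quadratic dual of $OS(U)$. Two facts about fibre-type arrangements are standard [FR, Ko, SY]. First, $H^*(\mathfrak h(U))=OS(U)$. Second,
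$$\dim\mathfrak h_w(U)=\dim\mathfrak h_w(U_0)+\dim\operatorname{Lie}_w(s),$$
where $\operatorname{Lie}(s)$ is the free Lie algebra on $s$ generators.

**Lemma 4.2.** *The map $\Lambda Q(U)\to OS(U)$, given by $d\log$ on $Q_1$ and by zero on $Q_w$ for $w\ge2$, is a quasi-isomorphism.*

*Proof.* It is a chain map because $d\log(1-f)\wedge d\log f=0$.

We first show, by induction on $w\ge2$, that $\delta$ is injective on $Q_w$. Let $a\in L_w(U)$ satisfy $\delta a\in L(F)\wedge L(U)$. Write the image of $\delta a$ in $L(F)\otimes Q$ as $\sum c_i\otimes b_i$, with the $c_i$ homogeneous and independent. The component of $\delta^2a=0$ in $L(F)\otimes\Lambda^2Q$ gives $\delta b_i=0$. By induction the $b_i$ have weight one. So we can write
$$\delta a\equiv\sum c_i'\wedge h_i\pmod{\Lambda^2L(F)},$$
where $c_i'\in L(F)$ and the $h_i$ are equations of the distinct removed hyperplanes in an affine chart containing $U$.

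Take the residue along $h_i=0$. By (3), $c_i'$ vanishes over a purely transcendental extension of $F$, so $c_i'=0$ by (F1). Thus $\delta a\in\Lambda^2L(F)$. An iterated specialization $\operatorname{Sp}:L(F(U))\to L(F)$ is the identity on $L(F)$, so $\delta(a-\operatorname{Sp}a)=0$. By (F1), $a\in L(F)$.

It follows that $Q(U)$ is finite-dimensional in each weight, and that its dual Lie algebra is generated in weight one. This dual is therefore a quotient of $\mathfrak h(U)$. By induction on $\dim U$, it remains to show that $L(U)/L(U_0)$ has dimension at least $\dim\operatorname{Lie}_w(s)$ in weight $w$.

Send a word $u$ in $a_1,\dots,a_s$ to $\operatorname{Cor}(t,u)$. Modulo $L(U_0)$ only the cuts at $t$ survive in (2), and they give deconcatenation. The map is injective in weight one. Its dual is thus a Lie homomorphism from $(L(U)/L(U_0))^\vee$ to the tensor algebra on $s$ letters, surjective in weight one. The image contains $\operatorname{Lie}(s)$. ∎

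### A projective bundle formula

A *good system* on $\mathbb P=\mathbb P_F^{N-1}$ is an order-preserving family $(U_i)_{i\in I}$ of good sets, indexed by a poset, such that $\{i:y\in U_i\}$ is nonempty and downward directed for every point $y$. By Lemma 4.1, the family of all good sets is a good system.

A good system computes sheaf cohomology, in the Zariski or the analytic topology:
$$R\Gamma(\mathbb P,-)=\operatorname{holim}_IR\Gamma(U_i,-). \tag{8}$$
Indeed, the sheaves $\bigoplus_{i_0\le\dots\le i_p}\mathbb Z_{U_{i_0}}$ form a resolution of $\mathbb Z$, because the stalks are chain complexes of directed posets.

Let a group $\Gamma$ act on $\mathbb P$ through $GL_N(F)$, and compatibly on $I$. Write $H^*_\Gamma(I,-)$ for the hypercohomology of the category $I\rtimes\Gamma$, with its cup product. Choose a linear form $h_i$ that vanishes nowhere on $U_i$. The ratios of these forms and their translates make up a 1-cocycle with values in units. It defines a class $\tau\in H^2_\Gamma(I,\Lambda L)$ of weight one, independent of the choices.

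**Proposition 4.3.** *$H^*_\Gamma(I,\Lambda L)$ is free over $H^*(\Gamma,\Lambda L(F))$, with basis $1,\tau,\dots,\tau^{N-1}$.*

*Proof.* By the Hochschild–Serre spectral sequence we may take $\Gamma=1$.

Filter $\Lambda L(U)$ by the ideals generated by the parts of $\Lambda L(F)$ of weight $\ge w$. This filtration is functorial and finite in each weight. Its associated graded complex is $\Lambda L(F)\otimes\Lambda Q(U)$. By Lemma 4.2, it suffices to prove that for every vector space $V$
$$H^*(I,V\otimes OS)=\bigoplus_{j<N}V\tau^j.$$
For $V=\mathbb C$ this follows from Brieskorn's theorem and (8), since $\tau$ becomes a nonzero multiple of the hyperplane class. Each $OS(U_i)$ is finite-dimensional, so the cochain complex is $\operatorname{Hom}(K_\bullet,V)$ for a chain complex $K_\bullet$ independent of $V$. The case $V=\mathbb C$ therefore implies the general case. ∎

Following Grothendieck, take $\Gamma=GL_N(F)$ and the system of all good sets. Define classes $c_m\in H^{2m}(\Gamma,\Lambda L(F))$, of weight $m$, by
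$$\tau^N-c_1\tau^{N-1}+\dots+(-1)^Nc_N=0. \tag{9}$$
The group $\Gamma$ acts trivially on $\Lambda L(F)$, so $c_{n+1}$ gives a map
$$c_{n+1}:H_{2n}(GL_N(F),\mathbb Q)\to H^2(L(F))_{n+1}.$$

**Proposition 4.4.** *If $R$ is a discrete valuation ring with fraction field $F$, then $\partial\circ c_{n+1}$ vanishes on the image of $H_{2n}(GL_N(R),\mathbb Q)$.*

*Proof.* Let $\Gamma=GL_N(R)$. Let $J$ be the poset of pairs $(U,U')$, with $U$ good over $F$ and $U'\subset\bar U$ good over $\kappa$. By Lemma 4.1, the sets $U'$ form a good system on $\mathbb P^{N-1}_\kappa$.

The Gauss valuation on $F(\mathbb P)$ and its uniformizer $\varpi\in R$ are $\Gamma$-invariant. A unit on $U$ of valuation zero reduces to a unit on $\bar U$. So (4) gives equivariant maps $L(U)\to L(U')\oplus\mathbb Q\varepsilon$.

Choose the linear forms $h_i$ primitive over $R$. Then $\tau$ maps to the corresponding class $\bar\tau$ over $\kappa$, with no $\varepsilon$-component. Write the image of $c_m$ as $c_m'+c_m''\varepsilon$. The $\varepsilon$-component of (9) is
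$$\sum_{m\ge1}(-1)^mc_m''\,\bar\tau^{N-m}=0.$$
Proposition 4.3 for $J$ gives $c_m''=0$. On $H_{2n}(\Gamma,\mathbb Q)$, the class $c''_{n+1}$ induces $\partial\circ c_{n+1}$, with values in $H^1(L(\kappa))_n\subset L_n(\kappa)$. ∎

## 5. The regulator

### Comparison with Beilinson's Chern classes

For a complex manifold $X$, let $\mathcal D(X)(m)$ be the complex of smooth complex forms on $X\times[0,1]$ whose restriction to $t=0$ lies in the Hodge filtration $F^m$ and whose restriction to $t=1$ is $\mathbb R(m)$-valued. The algebra $\mathcal D(X)=\bigoplus_m\mathcal D(X)(m)$ is the standard path model for analytic real Deligne cohomology with its product.

If $X$ is a curve and $n\ge1$, then
$$H^2(\mathcal D(X)(n+1))\cong H^1(X,\mathbb R(n)),\qquad\Phi\mapsto\pi_n\int_0^1\Phi,$$
where $\pi_n$ is the projection of $\mathbb C=\mathbb R(n)\oplus\mathbb R(n+1)$ onto $\mathbb R(n)$.

Let $F$ again be the function field of $C$. If $Y$ is $\operatorname{Spec}F$ or an open subset of $\mathbb P_F^{N-1}$, put $\mathcal D(Y)=\varinjlim\mathcal D(X(\mathbb C))$. Here $X$ runs over the open subsets of $C$, respectively of $\mathbb P^{N-1}_C$, that contain $Y$.

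For $Y$ good or equal to $\operatorname{Spec}F$, we construct a natural map of differential graded algebras
$$\Theta:\Lambda L(Y)\to\mathcal D(Y).$$
The construction uses Deligne's splitting and is close to Goncharov's twistor connection [G2].

Let $M\subset L(Y)$ be a subcoalgebra spanned by finitely many correlators, all defined on $X$. Give $\mathfrak g=\operatorname{Hom}(M,\mathbb C)$ the bracket $[y,y'](a)=-(y\wedge y')(\delta a)$. A flat $\mathfrak g$-valued 1-form is then the same as a differential graded algebra map from $\Lambda M$ to forms. Define a real structure $\sigma$ on $\mathfrak g$ by $(\sigma y)(a)=(-1)^w\overline{y(a)}$ for $a$ of weight $w$. Write $\omega^g=g^{-1}\omega g+g^{-1}dg$ for gauge transformation.

In a Hodge–Tate variation, the Hodge filtration splits the weight filtration. Let $\phi$ be the resulting trivialization by the associated graded. By Griffiths transversality the connection in this trivialization is $d+\omega$, with $\omega$ of weight one. Write $\bar\phi=\phi e^{2\lambda}$. Then the trivialization $\phi e^\lambda$ is real.

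These constructions respect tensor products, so by (F6) $\omega$ and $\lambda$ can be evaluated on correlators. Also by (F6), the values of $\lambda$ satisfy the linear relations of $M$ at every point of $X(\mathbb C)$ that is generic over $\mathbb Q$. By density they do so everywhere. We obtain a flat $\mathfrak g$-valued form $\omega$ and a smooth function $\lambda:X(\mathbb C)\to\mathfrak g$ such that:

- $\omega(f)=d\log f$ and $\lambda(f)=-\log|f|$ in weight one, and $\omega$ vanishes in higher weights;
- $\sigma\lambda=-\lambda$, and $\omega^{\exp\lambda}$ is fixed by $\sigma$.

The flat form $\omega^{\exp(t\lambda)}$ on $X(\mathbb C)\times[0,1]$ defines $\Theta$. The two properties give the boundary conditions at $t=0$ and $t=1$. The construction is compatible with enlarging $M$, with pullback, and with finite extensions of $F$.

Take $N=2n$. For local rings with infinite residue field, $H_{2n}(GL_N)=H_{2n}(GL)$ by [NS]. So $\alpha\in K_{2n}^{(n+1)}(C)$ has a Hurewicz image $h(\alpha)\in H_{2n}(GL_N(F),\mathbb Q)$. For each closed point $x$, this image comes from $GL_N(\mathcal O_{C,x})$.

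**Proposition 5.1.** *In $\varinjlim_{X\subset C}H^1(X(\mathbb C),\mathbb R(n))$ we have $\Theta(c_{n+1}(h(\alpha)))=\pm\,n!\operatorname{reg}(\alpha)$.*

*Proof.* By partitions of unity, $\mathcal D$ has the Mayer–Vietoris property on $\mathbb P_F^{N-1}$. Hence it satisfies Zariski descent, by the Brown–Gersten theorem. By (8),
$$H^*_\Gamma(I,\mathcal D)=H^*(\Gamma,\mathcal D(\mathbb P_F^{N-1})).$$
For a unit $f$, the form $\Theta(f)=d\log f-d(t\log|f|)$ is its usual Deligne class. So $\Theta(\tau)$ is, up to sign, the equivariant first Chern class of $\mathcal O(1)$.

Apply the multiplicative map $\Theta$ to (9). By the projective bundle formula in Deligne cohomology, $\Theta(c_m)$ is, up to sign, the $m$-th Deligne Chern class of the standard representation. By definition, the regulator is $\pm1/n!$ times the evaluation of this class, for $m=n+1$, on the Hurewicz image [B1, Gi]. ∎

### The integral of a cocycle

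**Proposition 5.2.** *Let $n\ge2$, and let $\xi\in P_n(F)\wedge L_1(F)$ be a cocycle. Suppose that the class of $\Theta(\xi)$ is represented by a smooth closed 1-form $\psi$ on $C(\mathbb C)$. Then, for holomorphic $\eta$,*
$$\int\psi\wedge\bar\eta=\frac{2^{n-1}n}{(n+1)!}\int\vartheta(\xi)\wedge\bar\eta .$$
*This remains true if each $\log|f|$ in the definition of $\vartheta$ is replaced by $\log|f|+c(f)$, for a homomorphism $c:F^\times\to\mathbb R$.*

*Proof.* Choose a finite-dimensional graded subcoalgebra $M\subset\bigoplus P_w(F)$ with $\xi\in\Lambda^2M$, and restrict $\omega$ and $\lambda$ to it. Adjoin a generator $z$ of weight $n+1$ with $\delta z=\xi$. The dual $\tilde{\mathfrak g}$ is a central extension of $\mathfrak g$ by $\mathbb Cz^\vee$. Every term of every cobracket has a factor of weight one. So the part $\mathfrak a$ of $\tilde{\mathfrak g}$ of weight $\ge2$ is an abelian ideal.

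Put $\omega(z)=\lambda(z)=0$. The form $\omega$ remains flat, since it is holomorphic on a curve. Hence $\Theta(\xi)=d\bigl(\omega^{\exp(t\lambda)}(z)\bigr)$. The form in parentheses has no $dt$-component and vanishes at $t=0$. With $\theta=\omega^{\exp\lambda}$, the class of $\Theta(\xi)$ is therefore represented by $r=\pi_n\theta(z)$.

The image of $\theta$ in $\mathfrak g$ is real, so $\theta-\sigma\theta=2rz^\vee$. Also $\sigma\theta=(\sigma\omega)^{\exp(-\lambda)}$. Transforming once more by $e^\lambda$ gives
$$\omega^S=\sigma\omega+2r\,z^\vee,\qquad S=e^{2\lambda}. \tag{10}$$

Modulo $z^\vee$ this reads $dS=S\,\sigma\omega-\omega S$. Let $v$ be a local coordinate at a puncture. Induction on the weight shows that, for some $a$, the components of $\lambda$ are $O(|\log|v||^a)$ and their derivatives are $O(|\log|v||^a/|v|)$. By (10), $r$ satisfies a bound of the second kind. So $r-\psi$ is the differential of a function of logarithmic growth. Stokes' theorem gives $\int\psi\wedge\bar\eta=\int r\wedge\bar\eta$.

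Define $y$ of weight one by $y(f)=\log|f|+c(f)$. Write
$$Se^{-2c}=e^{\ell}e^u,\qquad\ell=-2y,\quad u\in\mathfrak a.$$
The components of $u$ are polynomials in those of $\lambda$. Transform (10) by the constant $e^{-2c}$ and take $(1,0)$-parts. We use three facts: $\sigma\omega$ has type $(0,1)$, $(d\ell)^{1,0}=-\omega$, and $\mathfrak a$ is abelian. With $B=\operatorname{ad}\ell$, the result is
$$2r^{1,0}z^\vee=(du)^{1,0}+\Bigl(e^{-B}-\frac{1-e^{-B}}{B}\Bigr)\omega .$$
The coefficient of $B^n$ is $(-1)^nn/(n+1)!$. The definition of the bracket gives $((\operatorname{ad}y)^n\omega)(z)=\vartheta(\xi)$. Evaluating at $z$, we get
$$2r^{1,0}=(du(z))^{1,0}+\frac{2^nn}{(n+1)!}\,\vartheta(\xi).$$
Multiply by $\bar\eta$ and integrate. The term $d(u(z)\bar\eta)$ contributes zero, because $u(z)$ has logarithmic growth. ∎

## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Let $\xi_0\in\Lambda^2L(F)$ represent $c_{n+1}(h(\alpha))$. By Proposition 4.4, all its residues vanish.

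By Theorem B, the image of $\xi_0$ in $\Lambda^2\bar L$ is a coboundary over $\bar F$, and hence over a finite extension $F'$. If $n+1\le6$ we can take $F'=F$. So there is $\zeta\in L_{n+1}(F')$ with
$$\xi=\xi_0-\delta\zeta\in L_n(F')\wedge L_1(F').$$

Write $\xi=\sum b_j\wedge g_j$, with the $g_j$ linearly independent. The identity $\delta\xi=0$ is assertion 1. Its component in $\Lambda^2L_{\ge2}\otimes L_1$ shows that $b_j\in P_n(F')$.

Under field extension, residues are multiplied by ramification indices. Together with (3), this gives assertion 2.

By Proposition 5.1, the class of $\Theta(\xi)$ is $\pm n!\,\pi^*\operatorname{reg}(\alpha)$. Apply Proposition 5.2 on $C'$, and use
$$\int_{C'(\mathbb C)}\pi^*(\operatorname{reg}(\alpha)\wedge\bar\eta)=[F':F]\int_{C(\mathbb C)}\operatorname{reg}(\alpha)\wedge\bar\eta.$$
This gives assertion 3 after multiplying $\xi$ by a nonzero rational number. The statement for $n\le4$ follows from (F5). ∎

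*Proof of Corollary C.* Write $\sim$ for equality up to $\mathbb Q^\times$, and let $n\in\{4,5\}$. By modularity and Beilinson's theorem [B2], there is $\alpha\in K_{2n}^{(n+1)}(E)$ whose regulator is $L'(E,1-n)$ times a generator of $H^1(E(\mathbb C),\mathbb Q(n))^+$. The functional equation gives $L(E,n+1)\sim\pi^{2n}L'(E,1-n)$. Hence
$$\int\operatorname{reg}(\alpha)\wedge d\bar z\sim i\pi^{-n}\,\Omega\,L(E,n+1), \tag{11}$$
where $\Omega=\Omega^-$ for $n=4$ and $\Omega=\Omega^+$ for $n=5$.

Apply Theorem A with $C'=E$. By the last sentence of Proposition 5.2, we may replace each $\log|f|$ by the function $G_f$ obtained by subtracting its mean. By the Poincaré–Lelong formula, $G_f$ has Fourier series
$$G_f(z)=-\frac A{2\pi}\sum_x\operatorname{ord}_x(f)\sum_{\gamma\ne0}\frac{\chi_\gamma(z-x)}{|\gamma|^2}.$$
We have $d\log f=2(dG_f)^{1,0}$, $(d\chi_\gamma)^{1,0}=(\pi\bar\gamma/A)\chi_\gamma\,dz$, and $\int dz\wedge d\bar z=-2iA$. Therefore
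$$\int G_{h_1}\cdots G_{h_n}\,d\log h_0\wedge d\bar z\sim i\pi^{-n}A^{n+1}\,\mathcal K_n(\operatorname{div}h_0,\dots,\operatorname{div}h_n), \tag{12}$$
with $\mathcal K_n$ extended multilinearly to divisors.

The series converges absolutely. Indeed, $|\gamma|^{-1}$ lies in $\ell^3$, and every convolution power of $|\gamma|^{-2}$ lies in $\ell^{3/2}$ by Young's inequality. Termwise integration is justified by smoothing with the heat kernel, since $G_f\in L^p$ for all $p<\infty$ and $d\log f\in L^{3/2}$.

Combining (11), (12) and $A\sim\Omega^+\Omega^-$ proves the corollary. ∎

## References

- [B1] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985).
- [B2] A. Beilinson, *Higher regulators of modular curves*, Contemp. Math. 55 (1986).
- [Bo] V. Bolbachan, *On Goncharov's conjecture in next to Milnor degree*, arXiv:2404.06271.
- [CGRR] S. Charlton, H. Gangl, D. Radchenko, D. Rudenko, *On the Goncharov depth conjecture and polylogarithms of depth two*, arXiv:2210.11938.
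- [CMRR] S. Charlton, A. Matveiakin, D. Radchenko, D. Rudenko, *The Hopf algebra of formal multiple polylogarithms*, arXiv:2411.15071.
- [CRR] S. Charlton, D. Radchenko, D. Rudenko, *Multiple polylogarithms and the Steinberg module*, arXiv:2505.02202.
- [dJ] R. de Jeu, *Towards regulator formulae for curves over number fields*, arXiv:math/9811192.
- [FR] M. Falk, R. Randell, *The lower central series of a fiber-type arrangement*, Invent. Math. 82 (1985).
- [Ga] H. Gangl, *Multiple polylogarithms in weight 4*, arXiv:1609.05557.
- [Gi] H. Gillet, *Riemann–Roch theorems for higher algebraic K-theory*, Adv. Math. 40 (1981).
- [G1] A. Goncharov, *Deninger's conjecture on L-functions of elliptic curves at s = 3*, arXiv:alg-geom/9512016.
- [G2] A. Goncharov, *Hodge correlators*, J. reine angew. Math. 748 (2019).
- [GR] A. Goncharov, D. Rudenko, *Motivic correlators, cluster varieties and Zagier's conjecture on ζ_F(4)*, arXiv:1803.08585.
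- [Ko] T. Kohno, *On the holonomy Lie algebra and the nilpotent completion of the fundamental group of the complement of hypersurfaces*, Nagoya Math. J. 92 (1983).
- [KRS1] A. Kupers, D. Rudenko, I. Sierra, *The Goncharov Lie coalgebra of a field*, arXiv:2606.23863.
- [KRS2] A. Kupers, D. Rudenko, I. Sierra, *Mixed Tate motives over number fields*, arXiv:2608.26392.
- [MR] A. Matveiakin, D. Rudenko, *Cluster polylogarithms I: quadrangular polylogarithms*, arXiv:2208.01564.
- [NS] Yu. Nesterenko, A. Suslin, *Homology of the general linear group over a local ring, and Milnor's K-theory*, Math. USSR Izv. 34 (1990).
- [SY] B. Shelton, S. Yuzvinsky, *Koszul algebras from graphs and hyperplane arrangements*, J. London Math. Soc. 56 (1997).
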